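# Infinite cycles in an interacting Bose gas and a phase transition in the variational formula for its free energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adams, Collevecchio and König bounded the limiting free energy of a repulsive Bose gas by two variational formulas over stationary fields of finite Brownian loops. They left open whether the formula with prescribed density has a minimizer. We show that this formula, which gives the free energy at every temperature and density, has a phase transition. At low density it has a minimizer. In dimension $d\ge3$, for a bounded finite-range potential with small coupling constant $\lambda$ and densities of order $1/\lambda$, it has none, and a positive fraction of the particles lies in infinite cycles. Coupling, density and temperature stay fixed as the volume grows.

The proof extracts from the gas an Eulerian graph whose edges are joined uniformly at random at each vertex. A determinant identity and a multiscale capacity estimate show that these connections produce arbitrarily long trails.

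## 1. Introduction and main results

We prove that a weakly interacting Bose gas in three or more dimensions has infinite Feynman cycles, and we show how they appear in the variational formula of [ACK]. Section 1.4 describes earlier work and the limits of the result.

### 1.1. The model

Fix $\beta>0$ and let $\Lambda=\Lambda_L=(-L/2,L/2)^d$. Write $\mathbb W^t_{x,y}$ for the bridge measure of Brownian motion with generator $\Delta$. Its total mass is $(4\pi t)^{-d/2}e^{-|x-y|^2/4t}$. The partition function of $N$ bosons is

$$
Z_N^{(\mathrm{bc})}(\Lambda)=\frac1{N!}\sum_{\sigma\in\mathfrak S_N}\int_{\Lambda^N}dx\int\prod_{i}\mathbb W^\beta_{x_i,x_{\sigma(i)}}(dw_i)\,
\exp\Big\{-\sum_{i<j}\int_0^\beta v(|w_i(s)-w_j(s)|)\,ds\Big\}. \tag{1.1}
$$

As written, this is the boundary condition $\varnothing$. For $\mathrm{bc}=\mathrm{Dir}$ the bridges must stay in $\Lambda$. For $\mathrm{bc}=\mathrm{per}$, bridges and distances are those of the torus. In the last two cases (1.1) is the trace of $e^{-\beta\mathcal H_N}$ on symmetric functions, where $\mathcal H_N=-\sum_i\Delta_i+\sum_{i<j}v(|x_i-x_j|)$. Without a superscript we mean the Dirichlet condition. Limits $N\to\infty$ are taken with $|\Lambda|=N/\rho$.

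We work under the hypothesis of [ACK].

**Assumption (v).** The function $v:[0,\infty)\to[0,\infty]$ is measurable, $v(t)=O(t^{-h})$ at infinity for some $h>d$, $\alpha(v)=\int v(|x|)\,dx<\infty$, and $\liminf_{r\to0}v(r)>0$.

Dividing $\Lambda$ into small cubes gives constants $c_v,C_v>0$ such that, for $L\ge1$ and distinct points of $\Lambda$,

$$
\sum_{i<j}v(|x_i-x_j|)\ge c_vN^2/|\Lambda|-C_vN. \tag{1.2}
$$

### 1.2. Representation of the partition function

A *loop* of length $\ell(\gamma)=k$ is a closed path $\gamma:[0,k\beta]\to\mathbb R^d$. Its *legs* are the $k$ paths $\gamma(i\beta+\cdot)$ on $[0,\beta]$. Its *particles* are their starting points, and its *root* is $\gamma(0)$.

The reference process $\mathtt Q$ is the Poisson process of loops with intensity
$$\nu=\sum_{k\ge1}\frac1k\int dx\,\mathbb W^{k\beta}_{x,x}.$$
Roots of loops of length $k$ have density $q_k=(4\pi\beta)^{-d/2}k^{-1-d/2}$, and we put $\bar q=\sum_kq_k$.

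For a finite loop configuration $\omega$, let $N(\omega)$ be the number of particles and $N^{>k}(\omega)$ the number in loops longer than $k$. Let $H(\omega)$ be the sum of $\int_0^\beta v(|w(s)-w'(s)|)\,ds$ over unordered pairs of distinct legs.

Let $\mathtt Q^\Lambda$ be the law of those loops of $\mathtt Q$ that are contained in $\Lambda$, and let $\bar q_\Lambda|\Lambda|$ be their mean number. Then $\bar q_\Lambda\to\bar q$. The cycle expansion [ACK, Proposition 1.1] reads
$$Z_N(\Lambda)=e^{\bar q_\Lambda|\Lambda|}\,\mathtt Q^\Lambda\big[e^{-H}\mathbf 1\{N(\omega)=N\}\big].$$
The grand canonical Gibbs measure at chemical potential $\mu$ is

$$
d\mathbb G=\frac{e^{\bar q_\Lambda|\Lambda|+\beta\mu N(\omega)-H(\omega)}}{\Xi_\Lambda(\mu)}\,d\mathtt Q^\Lambda,\qquad \Xi_\Lambda(\mu)=\sum_Ne^{\beta\mu N}Z_N(\Lambda). \tag{1.3}
$$

Conditioning on $N(\omega)=N$ gives the canonical measure $\mathbb G_N$. Under it, the loops are the cycles of $\sigma$ in (1.1).

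### 1.3. The limiting free energy and infinite cycles

Let $P$ be a shift-invariant law of loop configurations, and let $P_\Lambda$ be the law of the loops rooted in $\Lambda$. The specific relative entropy
$$I(P)=\lim_{L\to\infty}|\Lambda|^{-1}\mathrm{Ent}(P_\Lambda|\mathtt Q_\Lambda)$$
exists [GZ]. Let $\Phi$ be half the sum of the interactions over ordered pairs of distinct legs, the first of which belongs to a loop rooted in the unit cube. Let $\varrho(P)$ be the particle density of $P$, and $\varrho^{>k}(P)$ the density in loops longer than $k$. Put $F(P)=I(P)+\langle P,\Phi\rangle$ and

$$
\chi^{(=)}(\rho)=\inf\{F(P):\varrho(P)=\rho\},\qquad \chi^{(\le)}(\rho)=\inf\{F(P):\varrho(P)\le\rho\}.
$$

Theorem 1.2 of [ACK] implies that, under Assumption (v),

$$
\bar q-\chi^{(=)}(\rho)\le\liminf_{N\to\infty}\frac{\log Z_N}{|\Lambda|}\le\limsup_{N\to\infty}\frac{\log Z_N}{|\Lambda|}\le\bar q-\chi^{(\le)}(\rho). \tag{1.4}
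$$

It also identifies the limit when $\rho e^{\beta\rho\alpha(v)}\le(4\pi\beta)^{-d/2}$. The infimum $\chi^{(\le)}$ is always attained [ACK, Section 1.3]. Attainment of $\chi^{(=)}$ is singled out there as the deeper question, related to condensation.

Our first theorem decides between the two bounds and describes low densities.

**Theorem 1.1 (Free energy).** *Let $d\ge1$ and $\beta>0$, and let $v$ satisfy Assumption (v).*

1. *For every $\rho>0$ and each of the three boundary conditions,*
$$\lim_{N\to\infty}|\Lambda|^{-1}\log Z_N^{(\mathrm{bc})}(\Lambda)=\bar q-\chi^{(=)}(\rho).$$
2. *The function $\chi^{(=)}$ is minimal on an interval $[\rho_-,\rho_+]\subset(0,\infty)$. The equality $\chi^{(\le)}(\rho)=\chi^{(=)}(\rho)$ holds if and only if $\rho\le\rho_+$.*
3. *For $\rho<\rho_-$ the infimum $\chi^{(=)}(\rho)$ is attained, and $\lim_{k\to\infty}\limsup_{N\to\infty}\mathbb G_N[N^{>k}/N]=0$.*

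Our main result shows that both conclusions of part 3 fail at high density.

**Theorem 1.2 (Infinite cycles).** *Let $d\ge3$, $\beta>0$ and $0<a_1<a_2$. Let $v_0$ be bounded, have compact support and satisfy Assumption (v). There are $\lambda_0,\kappa>0$ such that the following holds whenever*
$$v=\lambda v_0,\qquad 0<\lambda\le\lambda_0,\qquad a_1\le\lambda\rho\le a_2.$$

1. *For every $k\in\mathbb N$,*
$$\limsup_{N\to\infty}\frac1N\log\mathbb G_N\big(N^{>k}\le\kappa N\big)<0.$$
2. *Every minimizing sequence $(P_n)$ for $\chi^{(=)}(\rho)$ satisfies $\liminf_n\varrho^{>k}(P_n)\ge\kappa\rho$ for every $k$. In particular, the infimum $\chi^{(=)}(\rho)$ is not attained.*

So for each such potential and each fixed $\lambda\le\lambda_0$, the gas and its variational formula undergo a phase transition as $\rho$ increases. The fraction $\kappa$ does not depend on $\lambda$.

### 1.4. Relevance and discussion

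Feynman [F] proposed long cycles as the signature of condensation. They were established for the ideal gas by Sütő [S1], for a mean-field gas in [BCMP], and for annealed spatial permutations in [BU]. Quitmann and Taggi [QT] obtained macroscopic loops for a modified lattice Bose gas, and Elboim and Sly [ES] obtained infinite cycles for the interchange process in $d\ge5$. For the interacting continuum gas, Bellot, Dereudre and Maïda [BDM] constructed infinite-volume states that allow for infinite cycles, without deciding whether they occur.

The closest work is that of König [K]. He expresses the free energy at all densities through loops and interlacements, and shows that his formula equals a version without interlacements. An analogue for a simplified model is in [CJK]. Thus the identity in Theorem 1.1(1) is not our main novelty. We give a short proof under Assumption (v) because we need its grand canonical form.

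König conjectures that in $d\ge3$ the minimizer cannot consist of loops alone at large densities, and leaves this open. Theorem 1.2(2) excludes minimizers made of loops in the stated range. Theorem 1.1(2) also shows that the two bounds in (1.4) separate in every dimension, even $d=1$. Their separation, suggested in [ACK] as a criterion for condensation, therefore only marks the sign change of the chemical potential.

Condensation in the sense of the one-particle density matrix was recently proved for dilute gases at positive temperature; see [O] and its companion papers. That is a different order parameter [U], and we neither use it nor prove it. Sütő's preprints [S2] argue that condensation forces infinite cycles, and that both occur for nonnegative potentials of positive type. We do not rely on those arguments, and our potentials need not be of positive type.

Theorem 1.2 does not cover hard cores, strong coupling, or all large densities at a fixed $\lambda$. It does not locate the transition.

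Several tools are adapted from elsewhere.

- Lemma 3.1 extends the BEST theorem [AB]. Its proof uses the vanishing of expected minors of a random permutation matrix, as in [MSS].
- Random elimination as an unbiased approximation of a Schur complement comes from [KS] and its directed version [C+].
- Obtaining transience from an exact identity and a resistance bound is inspired by [DSZ] and [Sa].
- Counting dyadic trees in Lemma 3.5 follows Ráth [R].
- Lemma 4.1 uses the Fock space localization of [DG], which serves a similar purpose in [O].
- Section 5.1 uses Nummelin splitting [N].

To our knowledge, the new steps are Proposition 3.4, its self-consistent use through Lemma 3.5, and the reduction of the gas to uniform wirings.

## 2. The variational formula: Proof of Theorem 1.1

The lower bound is given by (1.4). We obtain the matching upper bound by tiling space with independent Gibbs samples. Write $\chi=\chi^{(=)}$.

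### 2.1. Preliminaries

The Mecke formula for $\mathtt Q^\Lambda$ gives, for $g\ge0$,

$$
\mathbb G\Big[\sum_{\gamma\in\omega}g(\gamma,\omega-\gamma)\Big]=\mathbb G\Big[\int_{\gamma\subset\Lambda}g(\gamma,\omega)\,e^{\beta\mu\ell(\gamma)-H(\omega+\gamma)+H(\omega)}\,\nu(d\gamma)\Big]. \tag{2.1}
$$

For $\phi\ge0$, expand $\prod_\gamma(1+(e^{\phi(\gamma)}-1))$ and apply (2.1) repeatedly. Since $v\ge0$,

$$
\mathbb G\big[e^{\sum_{\gamma\in\omega}\phi(\gamma)}\big]\le\exp\int_{\gamma(0)\in\Lambda}(e^{\phi}-1)e^{\beta\mu\ell}\,d\nu. \tag{2.2}
$$

By (1.2) and comparison with the ideal gas, for every $\mu'\le0$,

$$
\log Z_N\le|\Lambda|\sum_kq_ke^{\beta\mu'k}-\beta\mu'N-\beta\big(c_vN^2/|\Lambda|-C_vN\big). \tag{2.3}
$$

Hence $\log\Xi_\Lambda(\mu)=O(|\Lambda|)$ for every real $\mu$. Jensen's inequality gives $\beta\,\mathbb G[N]\le\log\Xi_\Lambda(\mu+1)$, so $\mathbb G[N]=O(|\Lambda|)$.

The functional $F$ is convex, so $\chi$ is convex. Clearly $\chi\ge0$ and $\chi(0)=\bar q$. A Poisson process of loops of length one shows that

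$$
\chi(\rho)\le\bar q-\rho+\rho\log(\rho/q_1)+\tfrac12\beta\alpha(v)\rho^2<\infty. \tag{2.4}
$$

We call $\mu$ a *chemical potential for* $\rho$ if $\beta\mu$ is a subgradient of $\chi$ at $\rho$. One exists for each $\rho>0$.

### 2.2. Dirichlet boundary condition

**Lemma 2.1 (Pressure).** *If $\mu$ is a chemical potential for $\rho$, then*

$$
\limsup_{L\to\infty}|\Lambda|^{-1}\log\Xi_\Lambda(\mu)\le\psi:=\bar q+\beta\mu\rho-\chi(\rho). \tag{2.5}
$$

*Proof.* Let $\Lambda'=\Lambda_{(1+\varepsilon)L}$. Tile space with translates of $\Lambda'$, place an independent sample of $\mathbb G$ in the central copy of $\Lambda$ in each tile, and shift uniformly. The resulting law $P$ is shift-invariant, with $\varrho(P)=\mathbb G[N]/|\Lambda'|$.

Convexity and additivity of relative entropy give
$$|\Lambda'|\,I(P)\le\mathrm{Ent}(\mathbb G|\mathtt Q_{\Lambda'})=\bar q|\Lambda'|+\beta\mu\,\mathbb G[N]-\mathbb G[H]-\log\Xi_\Lambda(\mu).$$
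Different samples are independent and at least $\varepsilon L$ apart, so
$$|\Lambda'|\,\langle P,\Phi\rangle\le\mathbb G[H]+C_\varepsilon L^{-h}\mathbb G[N]^2=\mathbb G[H]+o(|\Lambda|).$$
Adding these bounds and using the subgradient inequality,
$$|\Lambda'|^{-1}\log\Xi_\Lambda(\mu)\le\bar q+\beta\mu\varrho(P)-F(P)+o(1)\le\psi+o(1).$$
Let $L\to\infty$ and then $\varepsilon\downarrow0$. ∎

Since $Z_N\le e^{-\beta\mu N}\Xi_\Lambda(\mu)$, Lemma 2.1 and (1.4) prove part 1 for the Dirichlet condition. They also show that

$$
\mathbb G(N(\omega)=N)\ge e^{-o(N)}. \tag{2.6}
$$

By (2.3), $\liminf_{\rho\downarrow0}\chi(\rho)\ge\bar q$, and $\chi(\rho)\to\infty$ as $\rho\to\infty$. By (2.4), $\chi(\rho)<\bar q$ for small $\rho>0$. Convexity and the identity $\chi^{(\le)}(\rho)=\inf_{[0,\rho]}\chi$ now give part 2.

Let $\rho<\rho_-$. As $\chi$ is strictly decreasing on $[0,\rho]$, a minimizer for $\chi^{(\le)}(\rho)$ has density $\rho$; compare [ACK, Lemma 1.5]. Moreover $\mu<0$, so (2.2) gives
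$$\mathbb G\big[e^{\beta|\mu|N^{>k}}\big]\le\exp\Big(|\Lambda|\sum_{j>k}q_j\Big).$$
For each $\varepsilon>0$ and large $k$, the event $\{N^{>k}\ge\varepsilon|\Lambda|\}$ is therefore exponentially unlikely under $\mathbb G$. By (2.6) the same holds under $\mathbb G_N$. This proves part 3.

### 2.3. The other boundary conditions

We have $Z_N^{(\varnothing)}\ge Z_N$. In $\Lambda_{(1-\varepsilon)L}$, the torus distance is either Euclidean or at least $\varepsilon L$. Hence $Z_N^{(\mathrm{per})}(\Lambda)\ge e^{-o(N)}Z_N(\Lambda_{(1-\varepsilon)L})$. Continuity of $\chi$ gives the lower bounds.

For the upper bounds it suffices, by (2.5), to show that
$$Z_N^{(\mathrm{bc})}(\Lambda)\le e^{-\beta\mu N+o(N)}\,\Xi_{\Lambda'}(\mu),\qquad \Lambda'=\Lambda_{(1+\varepsilon)L}.$$

In the periodic case choose a Lipschitz function $u$, vanishing outside $\Lambda'$, with $\sum_{z\in\mathbb Z^d}u(\cdot+Lz)^2=1$ and $|\nabla u|\le C/(\varepsilon L)$. Multiplication by $\prod_iu(x_i)$ maps periodic wave functions isometrically to Dirichlet wave functions on $\Lambda'$. It raises the energy by at most $CN(\varepsilon L)^{-2}+CN^2L^{-h}=o(N)$. The min–max principle gives the claim.

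For $\mathrm{bc}=\varnothing$, the bridges between two points of $\Lambda$ that leave $\Lambda'$ have mass at most $\delta=Ce^{-c\varepsilon^2L^2}$. Suppose $j$ specified bridges do so. Drop their interactions and bound each by the kernel $\delta\mathbf 1_\Lambda(x)\mathbf 1_\Lambda(y)$, a positive operator of trace $\delta|\Lambda|$. The symmetrizer of all particles is dominated, as an operator, by that of the other $N-j$. Therefore
$$Z_N^{(\varnothing)}(\Lambda)\le\sum_j\binom Nj(\delta|\Lambda|)^jZ_{N-j}(\Lambda')\le e^{-\beta\mu N}\,\Xi_{\Lambda'}(\mu)\,(1+\delta|\Lambda|e^{\beta\mu})^N.$$
This completes the proof of Theorem 1.1. ∎

## 3. Random wirings of Eulerian graphs

This section does not involve the Bose gas. Proposition 3.4 shows that a set of vertices is unlikely to be rich in closed cycles if open trails connect it well to the boundary. Lemma 3.5 shows that any finite obstacle containing the origin has a well-connected subset of low complexity.

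### 3.1. A determinant identity

A *network* on a finite set $V$ is a finite directed multigraph on $V\cup\{\partial\}$, self-loops allowed, in which each $x\in V$ has the same number $n_x$ of incoming and outgoing edges. An edge $e$ runs from $e^-$ to $e^+$.

A *wiring* chooses at each $x\in V$ a bijection $\pi_x$ from incoming to outgoing edges. It splits the edges into *trails* from $\partial$ to $\partial$, whose edges we call *red*, and *cycles* in $V$, whose edges we call *blue*. Let $\mathbb P$ be the uniform law on wirings. Let $b_x$ be the number of blue edges entering $x$, which is also the number leaving $x$.

Fix $S\subset V$. An edge entering $x\in S$ is *direct* if, followed backwards, it reaches $\partial$ without passing through $S$. Let $k_x$ be the number of these edges. Then $k_S=\sum_{x\in S}k_x$ counts the trails that visit $S$. The numbers $k_x$ depend only on the wiring outside $S$.

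For an edge set $M$ and $f:V\to\mathbb R$, put $f(\partial)=0$ and
$$\mathcal E_M(f)=\sum_{e\in M}(f(e^+)-f(e^-))^2.$$
We omit $M$ when it is the set of all edges. The Laplacian is the $V\times V$ matrix
$$\mathcal L_{xy}=n_x\mathbf 1\{x=y\}-\#\{e:e^-=x,\ e^+=y\}.$$
Since in- and out-degrees agree,

$$
f^T\mathcal Lf=\tfrac12\mathcal E(f). \tag{3.1}
$$

Call a wiring $\pi$ of $V\setminus S$ *proper* if it creates no cycle inside $V\setminus S$. Concatenating edges along a proper wiring produces a network on $S$. We denote its Laplacian by $\mathcal L^\pi$.

**Lemma 3.1 (Expected determinants).** *Assume that all $n_x\ge1$. For every $S\times S$ matrix $\Theta$, extended by zero to $V\times V$,*

$$
\mathbb E\big[\mathbf 1\{\pi\text{ proper}\}\det(\mathcal L^\pi+\Theta)\big]=\frac{\det(\mathcal L+\Theta)}{\prod_{x\in V\setminus S}n_x}. \tag{3.2}
$$

*In particular, taking $S=\varnothing$, the probability of having no cycle is $\det\mathcal L/\prod_xn_x$.*

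*Proof.* For $x\in V\setminus S$, let $\Pi_x$ be a matrix whose rows are indexed by the incoming and whose columns by the outgoing edges at $x$. Consider the following matrix, indexed by $S$ together with all edges:
$$T(\Pi)=\begin{pmatrix}\operatorname{diag}(n_x)_{x\in S}+\Theta&-O\\-O'&1-W\end{pmatrix}.$$
Here $O_{xe}=\mathbf 1\{e^-=x\}$ and $O'_{ey}=\mathbf 1\{e^+=y\}$. The entry $W_{ee'}$ equals $\Pi_x(e,e')$ if $e^+=e'^-=x\in V\setminus S$, and is zero otherwise.

As a function of one $\Pi_x$, the determinant is a linear combination of the minors of $\Pi_x$, including the empty one. For a uniform permutation matrix, the entries have mean $1/n_x$. Minors of order at least two have mean zero, as one sees by exchanging two rows. The constant matrix $\bar\Pi_x\equiv1/n_x$ has exactly these minors. By independence,
$$\mathbb E\det T(\pi)=\det T(\bar\Pi).$$

If $\pi$ is not proper, the indicator of a cycle lies in the kernel of $T(\pi)$. If $\pi$ is proper, then $W$ is nilpotent, so $\det(1-W)=1$, and the Schur complement of $1-W$ is $\mathcal L^\pi+\Theta$. Thus $\mathbb E\det T(\pi)$ is the left side of (3.2).

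Finally, form the same matrix with $V$ in place of $S$, so that $W=0$. Eliminating the edge indices shows that its determinant is $\det(\mathcal L+\Theta)$. Eliminating the indices in $V\setminus S$ instead gives $\prod_{x\in V\setminus S}n_x\cdot\det T(\bar\Pi)$. ∎

**Lemma 3.2 (Many trails).** *Assume that all $n_x\ge1$ and that a wiring without cycles exists. Let $\mathbb P_0$ be the uniform law on such wirings. Let $p$ be the uniform probability vector on $S\ne\varnothing$, and suppose that $(p^Tf)^2\le r\,\mathcal E(f)$ for all $f$. Then $\mathbb P_0(k_S\ge1/(8r))\ge1/2$.*

*Proof.* By Lemma 3.1, $\mathcal L$ is invertible. For $g=\mathcal L^{-1}p$, (3.1) gives $(p^Tg)^2\le r\mathcal E(g)=2r\,p^Tg$. Hence $p^T\mathcal L^{-1}p\le2r$.

Apply the last statement of Lemma 3.1 to the network on $S$. It shows that, under $\mathbb P_0$, the wiring outside $S$ has density proportional to $\mathbf 1\{\pi\text{ proper}\}\det\mathcal L^\pi$. Take $\Theta=t\,pp^T$ in (3.2) and compare coefficients of $t$:
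$$\frac{\mathbb E[\mathbf 1\{\pi\text{ proper}\}\,p^T\operatorname{adj}(\mathcal L^\pi)p]}{\mathbb E[\mathbf 1\{\pi\text{ proper}\}\det\mathcal L^\pi]}=p^T\mathcal L^{-1}p.$$
The adjugate is entrywise nonnegative. Indeed, for $\varepsilon>0$ the matrix $\mathcal L^\pi+\varepsilon$ has positive determinant, and its inverse is a Neumann series with nonnegative terms. Discarding the wirings with $\det\mathcal L^\pi=0$ therefore gives
$$\mathbb E_0\big[p^T(\mathcal L^\pi)^{-1}p\big]\le2r.$$

Now let $g=(\mathcal L^\pi)^{-1}p$. The column sums of $\mathcal L^\pi$ are the numbers $k_y$, so $\sum_yk_yg(y)=1$. By Cauchy–Schwarz and (3.1) for the network on $S$,
$$1\le k_S\sum_yk_yg(y)^2\le2k_S\,g^T\mathcal L^\pi g=2k_S\,p^T(\mathcal L^\pi)^{-1}p.$$
Thus $\mathbb E_0[1/k_S]\le4r$, and Markov's inequality finishes the proof. ∎

### 3.2. Trails absorb cycles

**Lemma 3.3 (Switching).** *Conditionally on the wiring outside $S$,*
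$$\mathbb E\Big[\prod_{x\in S}b_x\Big]\le\prod_{x\in S}\frac{n_x}{1+k_x}.$$

*Proof.* Fix an incoming edge $f_x$ at each $x\in S$. It suffices to show that all of them are blue with probability at most $\prod_x(1+k_x)^{-1}$.

Take a wiring $\pi$ in which they are all blue. At each $x\in S$, either do nothing, or choose a direct edge $e_x$ entering $x$ and exchange the successors of $e_x$ and $f_x$. There are $\prod_x(1+k_x)$ choices. Call the result $\pi'$.

If a direct edge was not chosen, its continuation is unchanged, because the later edges of its trail are neither direct nor blue. This continuation contains none of the $f_y$. A chosen edge $e_x$ continues along the old cycle of $f_x$ until it meets one of the $f_y$, which it must do. So $\pi'$ determines the chosen edges, and hence also $\pi$. The map from $\pi$ and the choices to $\pi'$ is injective, which gives the bound. ∎

Let $M$ denote the random set of red edges.

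**Proposition 3.4.** *Let $m\in\mathbb N$, $C_0\ge1$ and $S\neq\varnothing$, and assume $n_x\le4dm$ on $S$. Let $\mathcal B$ be the event that $b_x\ge m$ for all $x\in S$ and that*

$$
\Big(\sum_{x\in S}f(x)\Big)^2\le\frac{C_0|S|}{m}\,\mathcal E_M(f)\quad\text{for all }f. \tag{3.3}
$$

*Then $\mathbb P(\mathcal B)\le2\big(4d\,m^{-1/(32dC_0)}\big)^{|S|}$.*

*Proof.* The event $\mathcal B$ depends only on $M$. The red edges form a network on the vertices that they touch, and by (3.3) these include $S$. Given $M$, the red wiring is uniform among the wirings of this network without cycles. Lemma 3.2 with $r=C_0/(m|S|)$ gives
$$\mathbb P(\mathcal B)\le2\,\mathbb P\Big(b_x\ge m\text{ on }S,\ \ k_S\ge\frac{m|S|}{8C_0}\Big).$$
Condition on the wiring outside $S$. Since $k_x\le4dm$, concavity of the logarithm shows that, when $k_S$ is this large,
$$\prod_{x\in S}(1+k_x)\ge(1+4dm)^{k_S/(4dm)}\ge m^{|S|/(32dC_0)}.$$
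Now apply Lemma 3.3 and Markov's inequality to $\prod_xb_x$. ∎

### 3.3. Exposed subsets of an obstacle

Given $X\subset\mathbb Z^d$, let $\mathcal D_A(f)$ be the sum of $(f(x)-f(y))^2$ over nearest-neighbour pairs $\{x,y\}\subset A$ that are **not** contained in $X$. Write $\mathcal D=\mathcal D_{\mathbb Z^d}$. The next lemma is the only place where $d\ge3$ is used.

**Lemma 3.5 (Exposed subsets).** *Let $d\ge3$. There are $C_*=C_*(d)\ge1$ and a family $\mathcal S$ of nonempty finite subsets of $\mathbb Z^d$, with at most $C_*^q$ members of cardinality $q$, with the following property. Every finite $X\ni0$ contains some $S\in\mathcal S$ such that*

$$
\Big(\sum_{x\in S}|f(x)|\Big)^2\le C_*|S|\,\mathcal D(f)\quad\text{for all finitely supported }f. \tag{3.4}
$$

*Proof.* We use twice that a rectangular grid in dimension $d\ge3$, with at least two vertices per side, stays connected when two vertices are removed. This holds for $\{0,1\}^d$, and adjacent unit cubes share at least four vertices.

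*Step 1: Boxes.* Fix a large odd integer $L$, depending only on $d$. The $j$-boxes are the cubes of $L^{jd}$ sites centred at points of $L^j\mathbb Z^d$. Each $(j+1)$-box has $L^d$ children, which are $j$-boxes. Let $\square_j$ be the $j$-box containing $0$.

A $0$-box is *dark* if it lies in $X$. A larger box is dark if it has at least two dark children. All other boxes are *lit*. For lit boxes define $f_{\{x\}}=f(x)$, and let $f_Y$ be the mean of $f_a$ over the lit children $a$ of $Y$.

*Step 2: Lit boxes conduct.* We claim that adjacent lit $j$-boxes satisfy

$$
(f_Y-f_{Y'})^2\le8^{-j}\,\mathcal D_{Y\cup Y'}(f). \tag{3.5}
$$

This is clear for $j=0$. For adjacent lit $(j+1)$-boxes, the children form a grid with at most two dark vertices. Extend $a\mapsto f_a$ to these by copying the value at a lit neighbour. This increases the sum of squared differences on the grid by at most a factor depending on $d$, because every subgrid of side five stays connected without the dark vertices. The Poincaré inequality on the grid then gives
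$$(f_Y-f_{Y'})^2\le C_dL^{2-d}\sum_{a\sim a'\text{ lit}}(f_a-f_{a'})^2\le2d\,C_dL^{2-d}\,8^{-j}\,\mathcal D_{Y\cup Y'}(f).$$
Choosing $L$ with $2dC_dL^{2-d}\le1/8$ completes the induction.

Now let $Y$ be a lit $(j+1)$-box and $Z$ an adjacent box of the same size. Call a lit child of $Y$ or $Z$ *accessible* if a chain of adjacent lit children of these two boxes joins it to the lit children of $Y$. The latter form a connected set. Summing (3.5) along chains, every accessible $a$ satisfies

$$
|f_a-f_Y|\le2L^d\,8^{-j/2}\,\mathcal D_{Z\cup Y}(f)^{1/2}. \tag{3.6}
$$

*Step 3: A dyadic tree.* Suppose $Z$ is dark. Then at least two of its dark children are adjacent to accessible children. Otherwise the outer boundary of the accessible set would have at most two elements, at most one in each of $Y$ and $Z$. The rest of the grid would be connected, hence accessible, and $Z$ would have at most one dark child.

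So each adjacent pair $(Z,Y)$, with $Z$ dark and $Y$ lit, has two offspring pairs $(Z_1,Y_1)$ and $(Z_2,Y_2)$ one level down. Here $Z_1\ne Z_2$ are dark children of $Z$, and $Y_i$ is accessible and adjacent to $Z_i$.

Since $X$ is finite and contains $0$, there is a largest $n$ such that $\square_n$ is dark. All other children of $\square_{n+1}$ are lit. Start with $Z=\square_n$ and an adjacent such child $Y^*$, and iterate down to level zero. The dark members of the final pairs form a set $S\subset X$ with $|S|=2^n$.

Let $\mathcal S$ consist of all sets obtained from some $\square_n$ by repeatedly choosing two distinct children. It has at most $L^{2d\,2^n}$ members of size $2^n$.

*Step 4: Summation.* The boxes $\square_j$ with $j>n$ are lit, and $f_{\square_j}\to0$ because $f$ has finite support. By (3.6),
$$|f_{Y^*}|\le C\,8^{-n/2}\mathcal D(f)^{1/2}.$$
At level $j<n$ there are $2^{n-j}$ pairs, with distinct dark members. A lattice edge lies in the union $Z\cup Y$ for at most $2d$ pairs of any given level. By (3.6) and Cauchy–Schwarz,
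$$\sum_{(Z,Y)\text{ at level }j}|f_Y-f_{\mathrm{parent}(Y)}|\le C\,8^{-j/2}\,2^{(n-j)/2}\,\mathcal D(f)^{1/2},$$
where $\mathrm{parent}(Y)$ is the lit member of the parent pair. Each pair at level $j$ has $2^j$ descendants at level zero. The pairs at level zero are distinct lattice edges counted in $\mathcal D$. Telescoping gives
$$\sum_{x\in S}|f(x)|\le\Big(2^{n/2}+C\sum_{j=0}^n2^j\,8^{-j/2}\,2^{(n-j)/2}\Big)\mathcal D(f)^{1/2}\le C'\,2^{n/2}\,\mathcal D(f)^{1/2}.\qquad∎$$

## 4. Local estimates for the gas

We show that the gas is unlikely to be too dense, or to have too few legs joining neighbouring cells, at many prescribed places at once.

Throughout, $v=\lambda v_0$ with $\lambda\le1$, and $\mu\in[\mu_1,\mu_2]$ for fixed $0<\mu_1<\mu_2$. Constants may depend on $d,\beta,v_0,\mu_1,\mu_2$, but not on $\lambda$, $\mu$ or $\Lambda$. Let $v_0$ vanish beyond $R_0$, and write $\|v_0\|$ for its supremum. Fix $D>R_0+2$ with $d\pi^2/(2D)^2\le\mu_1/2$. For $x\in\mathbb Z^d$ put
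$$C_j(x)=Dx+(-jD,jD)^d.$$
The occupation time of a set $A$ during an interval $I\subset[0,\beta]$ is
$$T(A,I)=\sum_{\text{legs }w}\int_I\mathbf 1_A(w(s))\,ds.$$
We abbreviate $T(A)=T(A,[0,\beta])$.

### 4.1. Upper bound on the density

**Lemma 4.1 (Dense cells).** *There is $K$ such that, for every interval $I$ and all sites $x_1,\dots,x_j$ with disjoint cubes $C_4(x_i)$,*
$$\mathbb G\big(T(C_4(x_i),I)>K|I|/\lambda\text{ for all }i\big)\le e^{-j|I|/\lambda}.$$

*Proof.* Let $A$ be the union of the cubes. On Fock space let $\mathcal K=\bigoplus_N(\mathcal H_N-\mu N)$, and let $\mathcal N_A$ count the particles in $A$. The Feynman–Kac formula and Hölder's inequality for traces give

$$
\mathbb G\big[e^{T(A,I)}\big]=\frac{\operatorname{Tr}e^{-(\beta-|I|)\mathcal K}e^{-|I|(\mathcal K-\mathcal N_A)}}{\operatorname{Tr}e^{-\beta\mathcal K}}\le\Big(\frac{\operatorname{Tr}e^{-\beta(\mathcal K-\mathcal N_A)}}{\operatorname{Tr}e^{-\beta\mathcal K}}\Big)^{|I|/\beta}. \tag{4.1}
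$$

Put $\delta=\operatorname{dist}(\cdot,A)$, $u=\frac12e^{-\delta}$ and $\bar u=\sqrt{1-u^2}$. Then $|\nabla u|^2+|\nabla\bar u|^2\le2u^2$ and $\mathbf 1_A\le4u^2$. Let $\mathcal J$ be the second quantization of the isometry $\varphi\mapsto(\bar u\varphi,u\varphi)$. It maps Fock space into the tensor product of two copies. Let $\mathcal K_0$ be the second quantization of $-\Delta+1+\delta$ with Dirichlet condition.

The IMS localization formula gives the following inequality of quadratic forms:
$$
\begin{aligned}
&\mathcal K-\mathcal N_A-\mathcal J^*(\mathcal K\otimes1+1\otimes\mathcal K_0)\mathcal J\\
&\qquad\ge\sum_{i<i'}\big(1-\bar u(y_i)^2\bar u(y_{i'})^2\big)v(|y_i-y_{i'}|)-\sum_i(\mu+7+\delta(y_i))\,u(y_i)^2,
\end{aligned}
$$
where the $y_i$ are the particle positions. The coefficient of $v$ is at least $u(y_i)^2$.

Divide space into cubes so small that $v_0$ is bounded below on each. A cube at distance $\delta'$ from $A$ that contains $n$ particles contributes at least
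$$e^{-2\delta'}\big(c\lambda n(n-1)-C(1+\delta')n\big)\ge-C\lambda^{-1}(1+\delta')^2e^{-2\delta'}.$$
The sum over all cubes is at least $-Cj/\lambda$. The min–max principle, applied for each total particle number, yields
$$\operatorname{Tr}e^{-\beta(\mathcal K-\mathcal N_A)}\le e^{Cj/\lambda}\operatorname{Tr}e^{-\beta\mathcal K}\,\operatorname{Tr}e^{-\beta\mathcal K_0}.$$
By the Golden–Thompson inequality,
$$\log\operatorname{Tr}e^{-\beta\mathcal K_0}=\sum_k\frac1k\operatorname{Tr}e^{-k\beta(-\Delta+1+\delta)}\le\bar q\int e^{-\beta\delta}\le Cj.$$
So (4.1) is at most $e^{Cj|I|/\lambda}$. Markov's inequality gives the lemma with $K=C+1$. ∎

### 4.2. Connectors

Let $0<\tau\le\min(\beta/4,1/2)$. Give each site a time window: $I_x=[0,\tau]$ if its coordinate sum is even, and $I_x=[\beta/2,\beta/2+\tau]$ if it is odd. An *$x$-piece* is a path on $I_x$ that stays in the ball $B(Dx,1)$ and has both endpoints in $B(Dx,\tau)$.

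Let $e=\{x,y\}$ be a lattice edge with $x$ even. A *connector* for $e$ is the restriction of a leg to $[0,\beta/2+\tau]$ that consists of an $x$-piece, a *middle piece* contained in $C_2(x)$, and a $y$-piece. For $\theta>0$ let
$$F_e=\{e\text{ has fewer than }\theta/\lambda\text{ connectors, and }T(C_4(x))\le K\beta/\lambda\}.$$

**Lemma 4.2 (Many connectors).** *For all $\tau$ and $\varepsilon>0$ there is $\theta>0$ such that the following holds for all sufficiently small $\lambda$. If the even endpoints $x_i$ of $e_1,\dots,e_j$ have disjoint cubes $C_4(x_i)\subset\Lambda$, then $\mathbb G(F_{e_1}\cap\dots\cap F_{e_j})\le\varepsilon^j$.*

*Proof.* Write $e=e_1$, $C_i=C_i(x_1)$ and $\mathcal A=F_{e_2}\cap\dots\cap F_{e_j}$. Changing paths inside $\overline{C_3}$ does not affect $\mathcal A$. By induction it suffices to prove $\mathbb G(F_e\cap\mathcal A)\le\varepsilon\,\mathbb G(\mathcal A)$. Put $\delta=\beta\mu_1/(4\|v_0\|)$.

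*Step 1: If the cell is nearly empty, insert a loop.* Let $k=\lfloor\lambda^{-1/2}\rfloor$, and let $\Gamma$ be the set of loops of length $k$ inside $C_1$. The lowest Dirichlet eigenvalue of $C_1$ is at most $\mu_1/2$, so $\nu(\Gamma)\ge k^{-1}e^{-k\beta\mu_1/2}$.

If $T(C_2)\le\delta/\lambda$, adding a loop from $\Gamma$ raises $H$ by at most $k\beta\mu_1/4+\beta\|v_0\|$. The new configuration contains at most $1+\delta/(\lambda k\beta)$ loops from $\Gamma$. Hence (2.1) gives

$$
\mathbb G\big(\mathcal A,\ T(C_2)\le\delta/\lambda\big)\le\Big(k+\frac{\delta}{\lambda\beta}\Big)e^{\beta\|v_0\|-k\beta\mu_1/4}\,\mathbb G(\mathcal A)\le\frac\varepsilon2\,\mathbb G(\mathcal A) \tag{4.2}
$$

for small $\lambda$.

*Step 2: Otherwise, insert a detour.* Fix $s\in[0,\beta)$, and let $N_s$ be the number of legs with $w(s)\in C_2$. We claim that

$$
\mathbb G[N_s;\,F_e\cap\mathcal A]\le C_\tau(\theta/\lambda+6)\,\mathbb G(\mathcal A), \tag{4.3}
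$$

where $C_\tau$ does not depend on $s$ or $\theta$.

The measure $\int da\,\mathbb W^{k\beta}_{a,a}$ is invariant under cyclic time shifts. So in the Mecke formula a sum over legs removes the factor $1/k$ from $\nu$. The distinguished loop may then be run on $[s,s+k\beta]$, starting from the position $a$ of the distinguished leg at time $s$.

For $a\in C_2$, $t\in[s,s+\beta/2]$ and $b\in\overline{C_3}$, define
$$\phi_a(t,b)=\frac{e^{\bar q_\Lambda|\Lambda|}}{\Xi_\Lambda(\mu)}\sum_{k\ge1}\int\mathbb W^{s+k\beta-t}_{b,a}(d\gamma')\,\mathtt Q^\Lambda\Big[e^{\beta\mu(k+N(\omega))-H(\eta)}\,\mathbf 1\{\gamma'\subset\Lambda,\ \eta\in F_e\cap\mathcal A\}\Big].$$
Here $\eta$ consists of $\omega$ and the arc $\gamma'$, run on $[t,s+k\beta]$. Energy, occupation times and connectors of $\eta$ are defined by reading time modulo $\beta$. Put $\phi_a(t,b)=0$ for $t<s$.

Let $\mathbb P_a$ be the law of Brownian motion $\gamma$ started from $a$ at time $s$. Let $\sigma$ be the minimum of $s+\beta/2$ and its exit time from $C_3$. Deleting the part of the distinguished loop before $\sigma$ does not increase $H$ and preserves $F_e\cap\mathcal A$. The strong Markov property gives

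$$
\mathbb G[N_s;\,F_e\cap\mathcal A]\le\int_{C_2}\mathbb E_a[\phi_a(\sigma,\gamma(\sigma))]\,da. \tag{4.4}
$$

Next let $\sigma'$ be the minimum of $s+9\beta/2$ and the exit time from $C_3$. Let $E$ be the event that $\gamma$ stays in $C_3$ up to time $s+3\beta$, is then in $C_2$, and forms a connector for $e$ from time $2\beta$ on. The time stretches before and after this connector have lengths in $[\beta/4,2\beta]$. So $\mathbb P_a(E)\ge c_\tau>0$, uniformly in $a$ and $s$.

On $E\cap\{\sigma'\ge s+4\beta\}$, attach $\gamma|_{[s,\sigma']}$ to an $\eta$ counted by $\phi_a(\sigma'-4\beta,\gamma(\sigma'))$. This closes a loop of length $k+4$. The new part covers each time modulo $\beta$ at most five times, so it adds at most $5\|v_0\|\beta(K+2)$ to $H$. The additional factor $e^{4\beta\mu}$ is at least one.

The new configuration lies in $\mathcal A$ and has at most $\theta/\lambda+6$ connectors for $e$. The second successor of its distinguished leg contains one of them, and each leg is the second successor of exactly one leg. The Mecke formula therefore gives

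$$
\int_{C_2}\mathbb E_a[\phi_a(\sigma'-4\beta,\gamma(\sigma'));\,E]\,da\le C(\theta/\lambda+6)\,\mathbb G(\mathcal A). \tag{4.5}
$$

To compare (4.4) and (4.5), start Brownian motion from $y\in C_3$ at time $s+\beta/2-t$. Stop it when it leaves $C_3$, or at time $s+\beta/2$. Let $U(y,t)$ be the expectation of $\phi_a$ at the stopping time and place. After truncating $\phi_a$, which monotone convergence permits, $U$ is a nonnegative solution of $\partial_tU=\Delta U$ in $C_3\times(0,\infty)$. The parabolic Harnack inequality [M] gives
$$U(a,\beta/2)\le C\inf_{y\in C_2}U(y,3\beta/2).$$
The left side is the integrand in (4.4). By the Markov property at time $s+3\beta$, the integrand in (4.5) is at least $c_\tau$ times the infimum. This proves (4.3).

Finally, integrate (4.3) over $s$. Since $\int_0^\beta N_s\,ds=T(C_2)$,
$$\mathbb G\big(F_e\cap\mathcal A,\ T(C_2)>\delta/\lambda\big)\le C_\tau\beta\delta^{-1}(\theta+6\lambda)\,\mathbb G(\mathcal A).$$
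For small $\theta$ and $\lambda$ this is at most $\frac\varepsilon2\mathbb G(\mathcal A)$. Adding (4.2) completes the proof. ∎

## 5. Infinite cycles: Proof of Theorem 1.2

We keep the setting of Section 4 and let $d\ge3$. Sections 5.1 and 5.2 prove the following estimate, and Section 5.3 deduces the theorem.

**Proposition 5.1.** *There are $c_*,\lambda_0>0$ such that, for $\lambda\le\lambda_0$, $\mu\in[\mu_1,\mu_2]$ and every $k$,*
$$\limsup_{L\to\infty}|\Lambda|^{-1}\log\mathbb G\big(N^{>k}\le c_*|\Lambda|/\lambda\big)<0.$$

The parameters are chosen in the following order. First come a small $\varepsilon$ and a large integer $m$, depending only on $d$ and fixed in (5.5). Then $\tau$ is fixed in (5.1), and $\theta$ by Lemma 4.2. Last comes $\lambda_0$, so small that Lemma 4.2 applies, $\theta/\lambda_0\ge2m$ and $e^{-\tau/\lambda_0}\le\varepsilon$.

### 5.1. Uniform wirings inside the gas

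Call $x\in\mathbb Z^d$ *inner* if $C_4(x)\subset\Lambda$. For each lattice edge between inner sites that has at least $\theta/\lambda$ connectors, select $2m$ of them uniformly at random, independently for different edges. Call the two window pieces of a selected connector *active*. A site $x$ has $n_x\le4dm$ active pieces.

Let $\mathcal F$ record the selection and the configuration with the active pieces erased, their endpoints being retained. At $x$, the erased pieces define a bijection $\pi_x$ from their initial points $y_1,\dots,y_{n_x}$ to their terminal points $y'_1,\dots,y'_{n_x}$.

**Lemma 5.2 (Conditional law).** *Given $\mathcal F$, the $\pi_x$ are independent. The law of $\pi_x$ is proportional to*
$$\mathcal W_x(\pi)=\int\prod_i\mathbb W^\tau_{y_i,y'_{\pi(i)}}(dw_i)\,\mathbf 1\{w_i\subset B(Dx,1)\text{ for all }i\}\,e^{-H_x},$$
*where $H_x$ is the interaction that involves at least one of the $w_i$.*

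*Proof.* Cut all legs at the times $0$, $\tau$, $\beta/2$ and $\beta/2+\tau$. By (1.1) and the Markov property, $\mathbb G$ is proportional to $e^{\beta\mu N-H}$ times the following measure on configurations in $\Lambda$: Lebesgue measure on the four point sets, counting measure on the bijections between consecutive sets, and bridge measures between matched points.

Identify each connector with its middle piece. Replace the active pieces at each $x$ by any $x$-pieces with the same sets of initial and terminal points. This does not change which middle pieces belong to connectors. So the selection remains admissible and keeps its probability, and the conditional law of the filling is given by the Gibbs weight.

Active pieces at different sites either live at different times or are more than $R_0$ apart. The weight therefore factorizes over sites. ∎

Call $x$ *dense* if $T(B(Dx,R_0+1),I_x)>K\tau/\lambda$. This event is $\mathcal F$-measurable: the active pieces at $x$ contribute exactly $n_x\tau$, and other active pieces contribute nothing.

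If $x$ is not dense, then $H_x\le n_x\|v_0\|K\tau$. Also $|y_i-y'_j|\le2\tau$. Let $\zeta(\tau)$ be the probability that a normalized bridge of duration $\tau$ from $0$ to $0$ leaves $B(0,1/2)$. Then, for all $\pi$,

$$
1\ge(4\pi\tau)^{dn_x/2}\,\mathcal W_x(\pi)\ge\big[(1-\zeta(\tau))\,e^{-\tau(1+\|v_0\|K)}\big]^{4dm}\ge1-\varepsilon, \tag{5.1}
$$

provided $\tau$ is small enough. So the conditional law of $\pi_x$ dominates $1-\varepsilon$ times the uniform law.

We may therefore generate the $\pi_x$ as follows. Toss independent coins, independent of $\mathcal F$, that fail with probability $\varepsilon$. At a site that is not dense, draw $\pi_x$ uniformly if the coin succeeds, and from the residual law if it fails. At a dense site, draw $\pi_x$ from its conditional law.

Call a site *frozen* if it is dense or its coin fails. Given $\mathcal F$, the coins and the bijections at frozen sites, the remaining $\pi_x$ are **independent and exactly uniform**.

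Call $x$ *sound* if neither $x$ nor any neighbour is frozen, and each of the $2d$ lattice edges at $x$ carries selected connectors.

**Lemma 5.3 (Unsound sites).** *Any $q$ given sites, which together with their neighbours are inner, are all unsound with probability at most $\varepsilon_1^q$. Here $\varepsilon_1$ depends only on $\varepsilon$ and $d$, and tends to zero with $\varepsilon$.*

*Proof.* If $x$ is unsound, then one of the following defects occurs at a site $y$ equal or adjacent to $x$:

- $T(C_4(y),I_y)>K\tau/\lambda$;
- $T(C_4(y))>K\beta/\lambda$;
- the coin at $y$ fails;
- $F_e$ occurs for an edge $e$ with even endpoint $y$.

The *type* of a defect records its kind, the offset $y-x$, the parity of $y$ and, in the last case, the direction of $e$. There are at most $C=C(d)$ types. By Lemmas 4.1 and 4.2, defects of one type at $j$ given sites of mutual sup-distance at least $8$ have probability at most $\varepsilon^j$.

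Among the $q$ sites choose $q'\ge15^{-d}q$ that are separated in this way. There are $C^{q'}$ assignments of types to them, and in each assignment some type occurs at least $q'/C$ times. The probability is thus at most $(C\varepsilon^{1/C})^{q'}$. ∎

### 5.2. Long loops: Proof of Proposition 5.1

Fix $R\in\mathbb N$. Let $J$ be a set of even sites at mutual sup-distance at least $2R+4$, such that all sites within distance $R+2$ of $J$ are inner. Put
$$V_z=z+\{-R,\dots,R\}^d,\qquad \bar V_z=z+\{-R-1,\dots,R+1\}^d,\qquad V=\bigcup_{z\in J}V_z.$$

*Step 1: The network.* Cut the loops at all active pieces, except those at frozen sites of $V$. Regard each arc between consecutive cuts as a directed edge between the corresponding sites, and merge all sites outside $V$ into $\partial$. This gives a network on the unfrozen sites of $V$.

The network is determined by $\mathcal F$, the coins and the bijections at frozen sites. Given these data, it is wired uniformly. Let $M$ be its set of red edges.

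Let $X$ consist of the unsound sites of $\bigcup_z\bar V_z$ and the sound sites $x\in V$ with $b_x\ge m$. We claim that, for $f$ vanishing outside the unfrozen sites of $V$,

$$
m\,\mathcal D(f)\le\mathcal E_M(f). \tag{5.2}
$$

Indeed, a lattice edge that contributes to $\mathcal D(f)$ touches $V$ and has a sound endpoint $x\notin X$. The middle pieces of its $2m$ selected connectors are then parallel edges of the network. If $x\notin V$, they touch $\partial$ and are all red. If $x\in V$, fewer than $m$ of them are blue, because $b_x<m$. This proves (5.2).

*Step 2: The centres are unlikely to lie in $X$.* Suppose $J\subset X$. Around each $z\in J$, apply Lemma 3.5 to $X\cap\bar V_z$ and $f\mathbf 1_{V_z}$. We obtain disjoint sets $S_z\subset X\cap\bar V_z$ with $S_z-z\in\mathcal S$. Let $S$ be their union. Cauchy–Schwarz and (5.2) give

$$
\Big(\sum_{x\in S}|f(x)|\Big)^2\le C_*|S|\,\mathcal D(f)\le\frac{C_*|S|}m\,\mathcal E_M(f). \tag{5.3}
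$$

Now fix a deterministic candidate $(S_z)_{z\in J}$ and put $q=|S|$. We bound the probability that $S\subset X$ and (5.3) holds.

By Lemma 5.3, at least half of $S$ is unsound with probability at most $2^q\varepsilon_1^{q/2}$. Otherwise the set $S'$ of sound sites of $S$ has $|S'|\ge q/2$. This set is determined by the data that fix the network. On our event, $S'\subset V$, $b_x\ge m$ on $S'$, and (3.3) holds for $S'$ with $C_0=2C_*$. Proposition 3.4 bounds the conditional probability by $2\varepsilon_2^{q/2}$, where
$$\varepsilon_2=4d\,m^{-1/(64dC_*)}\le1$$
for large $m$.

Each candidate thus has probability at most $(2\sqrt{\varepsilon_1}+2\sqrt{\varepsilon_2})^q$. Summing over candidates,

$$
\mathbb P(J\subset X)\le\Big(\sum_{q\ge1}\big[C_*(2\sqrt{\varepsilon_1}+2\sqrt{\varepsilon_2})\big]^q\Big)^{|J|}\le32^{-|J|}, \tag{5.4}
$$

where $\mathbb P$ now includes the selection and the coins, and where we fix $\varepsilon$ and $m$ so that

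$$
C_*(2\sqrt{\varepsilon_1}+2\sqrt{\varepsilon_2})\le1/33. \tag{5.5}
$$

*Step 3: Loops of large diameter.* Call a loop *wide* if its diameter is at least $R$. For each $z\in J$ fix a lattice edge $e_z$ at $z$. If $z\notin X$, more than $m$ selected connectors of $e_z$ are red. Each of them lies on a loop that meets both $B(Dz,1)$ and $B(Dy,1)$ for some $y\notin V$. Such a loop is wide.

Let $A_z$ be the event that fewer than $\theta/(4\lambda)$ particles in $B(Dz,1)$ belong to wide loops. Condition on a configuration in $A_z$. Either $e_z$ has fewer than $\theta/\lambda$ connectors, and then $z\in X$, or at most a quarter of its connectors lie on wide loops. In the second case Markov's inequality shows that, with probability at least $1/2$, fewer than $m$ of the selected ones do. Then again $z\in X$.

The selections at different $z$ are independent. By (5.4),

$$
\mathbb G\Big(\bigcap_{z\in J}A_z\Big)\le2^{|J|}\,32^{-|J|}=16^{-|J|}. \tag{5.6}
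$$

Applying (5.6) to subsets of $J$, we see that at least half of the events $A_z$, $z\in J$, occur with probability at most $2^{|J|}16^{-|J|/2}=2^{-|J|}$.

Split the admissible even sites into residue classes modulo $2R+4$, and apply this bound to each class. Outside an event of probability $e^{-c_R|\Lambda|}$, the event $A_z$ fails for at least $|\Lambda|/(5D^d)$ sites. Wide loops then contain at least $2c_*|\Lambda|/\lambda$ particles, where
$$c_*=\frac{\theta}{40D^d}.$$
The constant $c_*$ does not depend on $R$.

*Step 4: From diameter to length.* Fix $k$. Let $N'$ count the particles in wide loops of length at most $k$. By (2.2), $\mathbb G[e^{N'}]\le e^{\delta_R|\Lambda|}$, where $\delta_R\to0$ as $R\to\infty$ by dominated convergence. Choose $R$ with $\delta_R<c_*/\lambda$. Then $\{N'\ge c_*|\Lambda|/\lambda\}$ is exponentially unlikely. Together with Step 3 this proves Proposition 5.1. ∎

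### 5.3. Final step

*The chemical potential.* The trial state $\varphi^{\otimes N}$, with $\varphi$ a rescaled smooth function satisfying $\|\varphi\|_2=1$ and $\|\varphi\|_4^4\le2/|\Lambda|$, gives
$$\log Z_N\ge-\beta\alpha(v)N^2/|\Lambda|-o(N).$$
With Theorem 1.1 and (2.3), we obtain
$$\beta\lambda(c_{v_0}\rho^2-C_{v_0}\rho)\le\chi(\rho)\le\bar q+\beta\lambda\alpha(v_0)\rho^2.$$
A chemical potential $\mu$ for $\rho$ satisfies
$$\frac{\chi(\rho)-\bar q}{\rho}\le\beta\mu\le\frac{\chi(2\rho)-\chi(\rho)}{\rho}.$$
For $\lambda\rho\in[a_1,a_2]$ and small $\lambda$, it therefore lies in
$$[\mu_1,\mu_2]=[c_{v_0}a_1/2,\ 4\alpha(v_0)a_2+1].$$
Apply Proposition 5.1 with this interval, and put $\kappa=c_*/a_2$. For each $k$ there is $c_k>0$ such that, for large $\Lambda$,

$$
\mathbb G\big(N^{>k}\le\kappa\rho|\Lambda|\big)\le e^{-c_k|\Lambda|}. \tag{5.7}
$$

*Proof of part 1.* Divide (5.7) by the probability in (2.6).

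*Proof of part 2.* Let $\varrho(P)=\rho$ and $F(P)\le\chi(\rho)+\eta$. Let $P^\Lambda$ be the law of those loops of $P$ that are contained in $\Lambda$. We have three bounds:
$$\mathrm{Ent}(P^\Lambda|\mathtt Q^\Lambda)\le|\Lambda|I(P)+o(|\Lambda|),\qquad P^\Lambda[H]\le|\Lambda|\langle P,\Phi\rangle,\qquad P^\Lambda[N]=\rho|\Lambda|+o(|\Lambda|).$$
The first holds because relative entropy decreases under projection. The second follows from stationarity and $v\ge0$. The third follows by dominated convergence, since each loop is bounded. By (1.3) and (2.5),
$$\mathrm{Ent}(P^\Lambda|\mathbb G)\le|\Lambda|\big(F(P)-\bar q-\beta\mu\rho+\psi+o(1)\big)\le|\Lambda|(\eta+o(1)).$$

For every event $A$, the entropy inequality gives
$$P^\Lambda(A)\le\frac{\mathrm{Ent}(P^\Lambda|\mathbb G)+\log2}{\log(1/\mathbb G(A))}.$$
By (5.7), the event $\{N^{>k}\le\kappa\rho|\Lambda|\}$ thus has $P^\Lambda$-probability at most $\eta/c_k+o(1)$. Since $P^\Lambda[N^{>k}]\le|\Lambda|\varrho^{>k}(P)$, we conclude that
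$$\varrho^{>k}(P)\ge\kappa\rho\,(1-\eta/c_k).$$
This proves the statement about minimizing sequences.

A minimizer would satisfy $\varrho^{>k}(P)\ge\kappa\rho$ for every $k$. But $\varrho^{>k}(P)\to0$ for every $P$ of finite density. So no minimizer exists, and Theorem 1.2 is proved. ∎
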